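\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{assumption}[thm]{Assumption}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mcal}{\mathcal}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Nef}{Nef}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\vol}{vol}

\begin{document}
\title{Calabi-Yau threefolds have finitely many automorphism groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, up to isomorphism, only finitely many groups occur as the automorphism group of a Calabi-Yau threefold, and that the Calabi-Yau threefolds with infinite automorphism group form a bounded family.
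\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the question of which groups are automorphism groups of Calabi-Yau threefolds. By such a threefold we mean a complex projective manifold $X$ of dimension three with $K_X\sim0$ and $H^1(X,\OO_X)=0$.

The known restrictions depend on the Picard number. The group $\Aut(X)$ is finite if $\rho(X)\le2$ \cite{Og14}. Lazi\'c, Oguiso and Peternell \cite{LOP13} proved that it is finite or almost abelian of rank $1$ if $\rho(X)=3$, and pointed out that the finite groups which occur are unknown even if $\rho(X)=1$. For larger Picard numbers there are various examples with infinite groups \cite{Bor91,GM93,OT15}. The relation between such examples and the second Chern class is discussed in \cite{Ueh03,Og24}.

Xu \cite{Xu26} has recently bounded the Hodge numbers of Calabi-Yau threefolds, but whether these threefolds form finitely many families is open. We prove that their automorphism groups do form a finite list.

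\begin{thm}\label{thm:main}
There are groups $G_1,\dots,G_N$ such that the automorphism group of every Calabi-Yau threefold is isomorphic to one of the $G_i$.
\end{thm}

When the group is infinite, we bound the threefold itself.

\begin{thm}\label{thm:bounded}
The Calabi-Yau threefolds with infinite automorphism group form a bounded family.
\end{thm}

We treat finite and infinite groups separately. Proposition \ref{pro:finite} bounds the order of a finite group. Proposition \ref{pro:infinite} shows that an infinite group forces a nontrivial nef divisor orthogonal to $c_2(X)$, which gives Theorem \ref{thm:bounded}. Theorem \ref{thm:main} then follows from Proposition \ref{pro:family}, by which $\Aut(X)$ takes finitely many values in a family.

The list of groups is not effective, and we make no claim about birational automorphism groups. Two of our inputs are recent preprints: the boundedness of fibred Calabi-Yau threefolds \cite{EFGMS25} and the semiampleness of nef divisors \cite{Ope26a}. They are stated in Theorem \ref{thm:known} and are used only in the final deduction of the two theorems.

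Both cases rest on a Wronskian which vanishes too much along a diagonal. Determinants of jets at two points appear in \cite[Lemma 16.2]{Xu26} and \cite[Proposition 4.6]{UI26}. Passing to a diagonal quotient of $X\times X$, or to a projective bundle over it, is modelled on OpenAI's work on abundance and on uniform indices, see \cite{Ope26a,Ope26b}. Big divisors of minimal degree are used in \cite{Xu26}. Foliations attached to small Seshadri constants go back to \cite{Nak03,HK03}, and the use of Riemann-Roch for tensor bundles when $c_2(X)\cdot D=0$ goes back to \cite{Wil94}. Automorphisms of special and of very general members of a family are compared in \cite{Lut24}.

\section{Preliminaries}

Let $X$ be a Calabi-Yau threefold. The homomorphism $\Aut(X)\to\GL(N^1(X))$ has finite kernel. The class $c_2(X)$ is nonnegative on $\Nef(X)$ \cite{Miy87}, and $\Nef(X)$ is locally rational polyhedral inside the big cone \cite{Kaw97}. A \emph{fibration} of $X$ is a morphism with connected fibres onto a normal curve or surface.

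\begin{thm}\label{thm:known}
\begin{enumerate}
\item[(i)] Every nef divisor on a Calabi-Yau threefold is semiample.
\item[(ii)] The Calabi-Yau threefolds which have a fibration form a bounded family.
\item[(iii)] A Calabi-Yau threefold with infinite fundamental group has a fibration. Only finitely many Calabi-Yau threefolds without a fibration carry a nef and big divisor $D$ with $c_2\cdot D=0$.
\end{enumerate}
\end{thm}

Part (i) is a special case of \cite{Ope26a}, see also \cite[Lemma 15.1]{Li26}. Part (ii) is \cite[Corollary 1.2]{EFGMS25}. Part (iii) follows from the classification in \cite{OS01}.

We write line bundles additively. Let $Y$ be a projective manifold of dimension $n$. A class $\delta\in N_1(Y)_\R$ is \emph{movable} if it is nonnegative on effective divisors. Harder-Narasimhan filtrations exist for such classes, and maximal slopes add under tensor products \cite{GKP16}. A \emph{tensor bundle} is a tensor product of symmetric and exterior powers of $\Omega_Y$ and $T_Y$. If $K_Y\sim0$, then by \cite{CP19}
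\begin{equation}\label{eq:CP}
-c_1(\mcal G)\text{ is pseudoeffective for every subsheaf $\mcal G$ of a tensor bundle.}
\end{equation}

Let $A$ be a finite, possibly trivial, subgroup of $\Aut(Y)$. Let $L$ be a big $A$-linearised line bundle, and set $V_m=H^0(Y,mL)^A$. For a very general point $p$, let $B_t(p)$ be the common zero set of all sections in all the $V_m$ which have multiplicity $>tm$ at $p$. The \emph{successive minima} $\eps_1\ge\dots\ge\eps_n>0$ are
$$\eps_i=\min\{t\mid\dim_pB_t(p)>n-i\}.$$
We need the following results of Ambro and Ito \cite{AI20}, applied on $Y/A$. First,
\begin{equation}\label{eq:AI}
\eps_1\cdots\eps_n\le\vol(L)/|A|\le n!\,\eps_1\cdots\eps_n.
\end{equation}
Second, $\eps_n$ is the moving Seshadri constant: if $s<\eps_n$ is rational, then $V_m$ generates $sm$-jets at $p$ for large divisible $m$. Third, if $G$ is a component of $B_t(p)$ through $p$, then a section in $V_m$ of multiplicity $j$ at $p$ vanishes to order at least $j-tm$ along $G$; this is the differentiation lemma of \cite{EKL95}.

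The minima are homogeneous in $L$, hence defined for $\Q$-divisors. Nonzero sections in $V_m$ have multiplicity at most $\eps_1m$ at $p$. If $V_m$ defines a generically finite map, then $\eps_n\ge1/m$.

\begin{pro}\label{pro:gap}
Set $R=2^{n+5}n^2n!$, and assume that $\eps_k>R\eps_{k+1}$ for some $k$. Then there is a foliation $\mcal F\subseteq T_Y$ of rank $n-k$, with conormal sheaf $\mcal N\subseteq\Omega_Y$, such that:
\begin{enumerate}
\item[(i)] $\mcal F$ is invariant under the automorphisms of $(Y,L)$ which preserve all $V_m$;
\item[(ii)] if $\delta$ is movable and $\Omega_Y$ is $\delta$-semistable of slope zero, then
$$-\delta\cdot c_1(\mcal N)\le R\,(\delta\cdot L)/\eps_k;$$
\item[(iii)] a section in $V_m$ of multiplicity $j$ at a very general point vanishes to order at least $j-\eps_{k+1}m$ along the leaf through that point.
\end{enumerate}
\end{pro}
\begin{proof}
Filter $V_m\otimes\OO_Y$ by the kernels of the maps to the jet bundles of $mL$. The graded pieces are $\mcal U_{m,j}(mL)$ for subsheaves $\mcal U_{m,j}\subseteq\Sym^j\Omega_Y$. With $N_m=\dim V_m$ we have
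\begin{equation}\label{eq:sum}
\textstyle\sum_jc_1(\mcal U_{m,j})=-N_m\,mL.
\end{equation}
Let $U_m$ be the fibre of $\bigoplus_j\mcal U_{m,j}$ at a very general point $p$. It is the space of polynomials on $T_pY$ spanned by the leading terms of the sections in $V_m$. It has dimension $N_m$, and $U_mU_{m'}\subseteq U_{m+m'}$. It is closed under partial derivatives, as one sees by differentiating a family of sections $s_p$ of multiplicity $j$ at $p$ with respect to $p$.

For $v\in T_pY$, let $\deg_vf$ be the degree of $f(x+tv)$ in $t$, and set
$$d(v)=\sup\{\deg_v(f)/m\mid m>0,\ 0\ne f\in U_m\}.$$
Then $d(av+bv')\le d(v)+d(v')$. If $v$ lies in the tangent cone of $B_t(p)$, then $d(v)\le t$. Indeed, otherwise differentiation produces a form in some $U_m$ of degree $>tm$ which does not vanish at $v$. Hence there is a basis $v_1,\dots,v_n$ with $d(v_i)\le\eps_i$. On $F=\langle v_{k+1},\dots,v_n\rangle$ we have $d\le n\eps_{k+1}$.

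For every basis $v_1',\dots,v_n'$, counting monomials gives $N_m\le\prod(m\,d(v_i')+1)$. Thus $\prod\eps_i\le n!\prod d(v_i')$ by \eqref{eq:AI}. A vector $v\notin F$ can replace some $v_i$ with $i\le k$, and therefore
\begin{equation}\label{eq:large}
d(v)\ge\eps_k/n!\quad\text{for }v\notin F.
\end{equation}
So $F$ is the set of $v$ with $\partial_v^iU_m=0$ for all $m$ and all $i>n\eps_{k+1}m$. These conditions are algebraic over the function field of $Y$. They define a saturated subsheaf $\mcal F\subseteq T_Y$ with fibre $F$ at $p$, and (i) holds.

Set $\tau=\eps_{k+1}$. Both $B_\tau(p)$ and $B_{3\tau}(p)$ have dimension $n-k$ at $p$, so they have a common component $G\ni p$ of this dimension. Let $q\in G$ be very general. The differentiation lemma gives $B_\tau(q)\subseteq B_{3\tau}(p)$, hence $B_\tau(q)=G$ near $q$, and $T_qG=\mcal F_q$. Thus $\mcal F$ is integrable and $G$ is the closure of a leaf. This proves (iii).

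For (ii), assume that $e=-\delta\cdot c_1(\mcal N)>0$. Let $\mcal N/\mcal N'$ be the last Harder-Narasimhan quotient of $\mcal N$. The maximal slopes of $\mcal N'$, $\mcal N/\mcal N'$ and $\Omega_Y/\mcal N$ are at most $0$, $-e/n$ and $e$. Outside codimension two, $\Sym^j\Omega_Y$ has a filtration, ordered first by $b+c$ and then by $c$, with graded pieces
$$\Sym^a\mcal N'\otimes\Sym^b(\mcal N/\mcal N')\otimes\Sym^c(\Omega_Y/\mcal N).$$
Such a piece has maximal slope at most $-(b+c)e/n+2ce$.

Consider the induced filtrations of the $\mcal U_{m,j}$. Every nonzero piece has $c\le n\eps_{k+1}m$. Choose $v\notin F$ annihilated by $\mcal N'$, and by \eqref{eq:large} a form $f\in U_{m_0}$ with $\deg_vf\ge m_0\eps_k/(2\,n!)$. For $m=2lm_0$ and $l$ large, the subspace $f^lU_{m/2}\subseteq U_m$ has dimension at least $2^{-n-1}N_m$. So the pieces with $b+c\ge m\eps_k/(4\,n!)$ have total rank at least $2^{-n-1}N_m$. Now \eqref{eq:sum} gives
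$$\delta\cdot L\ge e\Big(\frac{\eps_k}{2^{n+3}\,n\,n!}-2n\eps_{k+1}\Big)\ge\frac{e\,\eps_k}R.\qedhere$$
\end{proof}

\begin{lem}\label{lem:sections}
Assume that $K_Y\sim0$, and let $\mcal T$ be a tensor bundle. If a subspace $S\subseteq H^0(Y,\mcal T(L))^A$ generates a sheaf of rank $r$, then
$$\dim S\le2r\binom{\lfloor2\eps_1\rfloor+n}n.$$
\end{lem}
\begin{proof}
Assume that $r>0$. Let $\mcal G(L)$ be the saturation of the sheaf generated by $S$, and let $p$ be very general. The subspace $S'\subseteq S$ of sections of multiplicity $>2\eps_1$ at $p$ has codimension at most $r\binom{\lfloor2\eps_1\rfloor+n}n$. Let $r'$ be the rank of the sheaf it generates. A wedge product of $r'$ sections from $S'$ and $r-r'$ sections from $S$ is a nonzero invariant section $s$ of $rL+\det\mcal G$, of multiplicity at least $2r'\eps_1$ at $p$.

By \eqref{eq:CP}, $L-l\det\mcal G$ is big for every $l>0$, so a multiple of it has a nonzero invariant section. Multiplying this section by a power of $s$ gives $2r'l\le rl+1$. Hence $r'\le r/2$, and we conclude by induction on $r$.
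\end{proof}

\begin{lem}\label{lem:wronskian}
Let a diagonalisable group act on $Y$ and on a line bundle $M$. Let $V\subseteq H^0(Y,M)$ be a stable subspace which generates $k$-jets at some point, and set $N=\binom{n+k}n$. Let $\Delta\subseteq Y$ be a submanifold such that the sections vanishing to order at least $2k$ along $\Delta$ have codimension at most $N/2$ in $V$.

Then $NM+\frac{Nk}{n+1}K_Y$ has a nonzero semi-invariant section which vanishes to order at least $Nk/2$ along $\Delta$.
\end{lem}
\begin{proof}
Choose $N$ eigenvectors in $V$ whose $k$-jets form a basis at that point. The wedge product of their jets is a nonzero semi-invariant section of the determinant of the jet bundle, which is the stated line bundle. After a constant change of basis, at least $N/2$ of the chosen sections vanish to order $2k$ along $\Delta$. Their $k$-jets vanish to order $k$.
\end{proof}

\section{The case of finite groups}

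\begin{pro}\label{pro:finite}
There is a constant $J$ such that $|G|\le J$ for every finite group $G$ of automorphisms of a Calabi-Yau threefold $X$ with finite fundamental group.
\end{pro}
\begin{proof}
Lifting $G$ to the universal cover, we may assume that $X$ is simply connected. Then $\Omega_X$ is stable for a fixed ample class $H$. A maximal normal abelian subgroup of a $p$-group is its own centraliser, so it suffices to bound the order of an abelian subgroup $A\subseteq G$. Among the big $A$-linearised line bundles, choose $D$ with $H^2\cdot D$ minimal.

Let $\eps_1,\eps_2,\eps_3$ be the minima of $(X,A,D)$. Let $\eps_1',\dots,\eps_6'$ be those of $(X\times X,A,D\boxtimes D)$, where $A$ acts diagonally.

\emph{Step 1. All these minima are at least a universal constant $c_0>0$.} The quotient $X/A$ with its branch divisor $\sum(1-1/e_i)\Delta_i$ is a $\Q$-factorial klt Calabi-Yau pair. The $e_i$ are bounded by \cite[Theorem 1.5]{HMX14}. Hence a bounded multiple of $D$ is the pullback of a big Weil divisor $D_0$. By \cite[Corollary 1.4]{Bir23}, a bounded multiple of a nef and big Weil divisor on such a pair defines a birational map. We apply this on a minimal model of $D_0$. Thus for a universal $m$ the invariant sections of $mD$, and so also those of $m(D\boxtimes D)$, define a generically finite map.

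\emph{Step 2. The ratios $\eps_1/\eps_3$ and $\eps_1'/\eps_6'$ are universally bounded.} Suppose that $\eps_k/\eps_{k+1}>\max\{R,2R/c_0\}$. By \eqref{eq:CP}, Proposition \ref{pro:gap}(ii) applies to every movable class, so $D+2c_1(\mcal N)$ is pseudoeffective. Then $D+\det\mcal N$ is big and $A$-linearised. By stability it has smaller degree than $D$, a contradiction.

A similar gap among the $\eps_i'$ gives a sheaf $\mcal N\subseteq\Omega_{X\times X}$ which is invariant under $A\times A$ and under the exchange of the factors. Then $\det\mcal N=M\boxtimes M$ with $M$ an $A$-linearised line bundle, and $D+M$ is big. The bundle $\Omega_{X\times X}$ is the sum of two non-isomorphic stable bundles of slope zero, and $\mcal N$ is neither of them. So $H^2\cdot M<0$, again a contradiction.

\emph{Step 3. We have $\eps_6'\le35\eps_1$.} Otherwise choose a rational $s$ with $35\eps_1<s<\eps_6'$. Let $m$ be large and divisible, and set $k=sm$ and $N=\binom{k+6}6$. The space $V=H^0(m(D\boxtimes D))^A$ is stable under $A\times A$ and generates $k$-jets at a general point. By Lemma \ref{lem:sections}, vanishing to order $2k$ along the diagonal imposes at most
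$$\sum_{j<2k}\dim H^0(X,\Sym^j\Omega_X(2mD))^A\le2\binom{2k+2}3\binom{\lfloor4m\eps_1\rfloor+3}3$$
conditions on $V$. The ratio of this bound to $N/2$ tends to $40960(\eps_1/s)^3<1$.

Lemma \ref{lem:wronskian} gives an $(A\times A)$-semi-invariant section of $Nm(D\boxtimes D)$ of order at least $Nk/2$ along the diagonal. Restricting its $|A|$-th power to $X\times\{p\}$, for $p$ very general, we get $s/2\le\eps_1$. This is a contradiction.

Finally, $\vol(D\boxtimes D)=20\vol(D)^2$, so \eqref{eq:AI} gives
$$20\,|A|\,\eps_3^6\le20\vol(D)^2/|A|\le6!\,(\eps_1')^6.$$
Steps 2 and 3 now bound $|A|$.
\end{proof}

\section{The case of infinite groups}

This section and the next one prove the following.

\begin{pro}\label{pro:infinite}
If $X$ is a Calabi-Yau threefold and $\Aut(X)$ is infinite, then there is a nef divisor $D\not\equiv0$ with $c_2(X)\cdot D=0$.
\end{pro}

We argue by contradiction.

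\begin{assumption}\label{assumption}
Let $X$ be a Calabi-Yau threefold such that $\Nef(X)\cap c_2(X)^\perp$ contains no nonzero rational class. Let $g\in\GL(N^1(X))$ be an element of infinite order induced by an automorphism, and let $H$ be a very ample divisor.
\end{assumption}

We use the Hodge index theorem in two forms. Two nonproportional classes $x,x'$ in the closed movable cone of divisors satisfy $xx'H>0$. If $a$ is nef and the form $x\mapsto ax^2$ is nonnegative on a plane, then $ax\equiv0$ for some $x\ne0$ in that plane.

\begin{lem}\label{lem:uv}
Under Assumption \ref{assumption}, there are nonzero nef classes $u,v\in c_2(X)^\perp$ and numbers $\lambda,\mu>1$ such that
$$gu=\lambda u,\quad gv=\mu^{-1}v,\quad u^2\equiv v^2\equiv0,\quad uv\not\equiv0.$$
\end{lem}
\begin{proof}
If $g$ has spectral radius $1$, then we may assume it is unipotent. The last nonzero class $(g-1)^kH$ is integral, and it is nef as a limit of rescaled classes $g^lH$. For a suitable $H$ we have $k\ge1$, so this class lies in $c_2(X)^\perp$. This is excluded.

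So $g$ and $g^{-1}$ have spectral radii $\lambda,\mu>1$, with nef eigenvectors $u,v$ by \cite{Bir67}. They lie in $c_2(X)^\perp$, since $c_2(X)$ is invariant. If $u+v$ were big, it would lie in the relative interior of a locally rational polyhedral face of $\Nef(X)$, and $c_2(X)$ would vanish on this face. So the cubic form vanishes on $\R u+\R v$.

The Hodge index theorem gives $uv\not\equiv0$ and a linear relation between $u^2$ and $uv$. These classes have different eigenvalues, hence $u^2\equiv0$. Likewise $v^2\equiv0$.
\end{proof}

Set $\alpha=u+v$ and $\gamma=\alpha^2=2uv$. Let $\mcal E$ be the set of prime divisors $E$ with $\gamma\cdot E=0$.

\begin{lem}\label{lem:nef}
Let $S\in|H|$ be smooth. Let $x$ be a rational class which is not big, such that $x^3=0$ and $x|_S$ is nef and big. Then $x$ is nef.
\end{lem}
\begin{proof}
Let $t>0$ be rational and $m$ large and divisible. We have $H^1(S,m(x+tH)+iH)=0$ for all $i\ge0$. Hence $H^2(X,m(x+tH))=0$ by Serre vanishing, and
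$$\vol(x+tH)\ge(x+tH)^3\ge3t\,x^2H.$$

Suppose that $x\cdot C<0$ for a curve $C$. A section of order $r$ along $C$ has a nonzero leading term with values in $\Sym^r\Omega_X$ on the normalisation of $C$. Comparing degrees, we find $c>0$ such that, for all small $t$ and all $i\le tm$, every section of $mx+iH$ has order at least $cm$ along $C$.

Blow up $S$ at a point of $S\cap C$, with exceptional curve $e$. Filtering by the order along $S$ and using $\vol(x)=0$, we obtain
$$\vol(x+tH)\le3t\vol\big((x+tH)|_S-ce\big).$$
Letting $t\to0$, the positive part $Q$ of $x|_S-ce$ satisfies $Q^2\ge(x|_S)^2\ge Q\cdot x|_S$. The Hodge index theorem gives $Q\equiv x|_S$, which is absurd.
\end{proof}

\begin{lem}\label{lem:E}
Under Assumption \ref{assumption}, the set $\mcal E$ is finite, and $\alpha|_E\equiv0$ for all $E\in\mcal E$. Every pseudoeffective integral class in $\gamma^\perp$ lies in the span of $\mcal E$.
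\end{lem}
\begin{proof}
Let $a$ be a positive combination of $u$ and $v$, and let $x\in\gamma^\perp$. The Hodge index theorem on $\R a+\R x$ shows that $ax^2\le0$, and that equality implies $ax\in\R\gamma$. In particular, every movable divisor class $x\in\gamma^\perp$ satisfies
\begin{equation}\label{eq:kernel}
ux\in\R\gamma\quad\text{and}\quad vx\in\R\gamma.
\end{equation}

We claim that \eqref{eq:kernel} holds for every $E\in\mcal E$. The divisors in $\mcal E$ with $\alpha E^2<0$ have pairwise nonnegative products for a negative semidefinite form, so there are finitely many of them. They are permuted by $g$. But a periodic class $E$ has $uE^2=vE^2=0$. Hence there are none, and the claim follows.

Suppose that $\mcal E$ is infinite. Then a linear relation among its members gives a nonzero integral movable class $Q\in\gamma^\perp$. Suppose instead that $\mcal E$ is finite and that a pseudoeffective integral class $M\in\gamma^\perp$ lies outside its span. Then the negative part of the divisorial Zariski decomposition of $M$ \cite{Nak04} is supported on $\mcal E$, and we let $Q$ be the positive part.

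In both cases $\mcal E$ and the classes $g^lQ$ span a rational subspace $V\subseteq\gamma^\perp$ on which \eqref{eq: kernel} holds. Moreover, $g$ has determinant $\pm1$ on a nonzero quotient of the span of the $g^lQ$. By \cite{Bir67}, $V$ contains movable eigenvectors with eigenvalues $\ge1$ and $\le1$.

Let $w\in V$ be a movable eigenvector which is not proportional to $u$. Then $uw$ is a nonzero multiple of $\gamma$, so $w$ has eigenvalue $\mu^{-1}$. Now $vw$ and $\gamma$ have different eigenvalues, so $vw\equiv0$ and $w\in\R v$. Therefore $u,v\in V$.

Let $W\subseteq V$ be the smallest rational subspace containing $u$ and $v$. The condition that $xyy'=0$ for all $y,y'\in V$ is rational in $x$, and it holds for $u$ and $v$ by \eqref{eq:kernel}. So the cubic form vanishes on $W$. No class in $W$ is big, as $W\subseteq\gamma^\perp$.

For $S\in|H|$ smooth, $\alpha|_S$ is nef and big. Write it as an ample class plus an effective divisor. A class close to $\alpha|_S$ can be negative only on components $C$ of this divisor with $\alpha\cdot C=0$, and these are orthogonal to $W$. By Lemma \ref{lem:nef}, all rational classes in $W$ close to $\alpha$ are nef. Since $W\subseteq c_2(X)^\perp$, this contradicts Assumption \ref{assumption}.

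Finally, each $E\in\mcal E$ is now periodic. Comparing eigenvalues in \eqref{eq:kernel} gives $uE\equiv vE\equiv0$.
\end{proof}

\section{The contraction of the divisors in $\mcal E$}

We keep Assumption \ref{assumption} and the notation above. Let $\Sigma$ be the sum of the divisors in $\mcal E$, and set $U=X\setminus\Sigma$.

\begin{lem}\label{lem:model}
There is a $\Q$-factorial projective threefold $X'\supseteq U$ with canonical singularities, $K_{X'}\sim0$ and $\dim(X'\setminus U)\le1$, such that:
\begin{enumerate}
\item[(i)] $\alpha$ descends to a nef class on $X'$, which has degree zero on at most countably many curves;
\item[(ii)] the orbifold Chern class $\hat c_2$ of $X'$ satisfies $\hat c_2\cdot\alpha=0$ and $\hat c_2\not\equiv0$;
\item[(iii)] a singular Ricci-flat metric on $X'$ has holonomy $\SU(3)$.
\end{enumerate}
\end{lem}
\begin{proof}
The positive part $Q$ of $\Sigma$ satisfies $\alpha HQ=0$ and $Q^2H\ge0$, whereas $\alpha^2H>0$. So $Q\equiv0$, and a minimal model program for $(X,\eta\Sigma)$, with $\eta>0$ small, contracts all of $\Sigma$. Its steps are $\alpha$-trivial and do not change $U$. Let $X'$ be the result. All curves in $X'\setminus U$ are $\alpha$-trivial. No divisor on $X'$ is orthogonal to $\alpha^2$, so none is covered by $\alpha$-trivial curves. This gives (i).

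The second Chern class of a common resolution pushes forward to $c_2(X)$ and to $\hat c_2$, up to cycles supported outside $U$. Hence $\hat c_2\cdot\alpha=0$.

By \cite{Dru18,GGK19}, either (iii) holds, or $X'$ has a quasi-\'etale cover which is an abelian threefold or the product of a possibly singular K3 surface with an elliptic curve. In the product case, $\hat c_2\cdot\alpha=0$ makes all the elliptic curves $\alpha$-trivial, contradicting (i). In the abelian case, (i) and translations show that $X'$ has no $\alpha$-trivial curves at all. Then $X'\setminus U$ is finite and $X\to X'$ is a morphism. The pullback of an ample divisor lies in $c_2(X)^\perp$, which is excluded. Thus (iii) holds, and $\hat c_2\not\equiv0$ by \cite{SW94}.
\end{proof}

For $y\in N^1(X')_\R$, set $q(y)=2y^3-\hat c_2\cdot y$.

\begin{lem}\label{lem:RR}
After replacing $\alpha$ by a large multiple, we have $\hat c_2=\kappa\alpha^2$ with $0<|\kappa|<1$. Moreover, for every rational class $y$ on $X'$ close to $\alpha$ or to $\alpha/2$,
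$$\limsup_j\,j^{-5}\,h^0\big(U,\Sym^j\Omega_U(jy)\big)\ge q(y)/24,$$
where $j$ runs over sufficiently divisible integers.
\end{lem}
\begin{proof}
Let $\mcal S_j$ be the reflexive extension of $\Sym^j\Omega_U$ to $X'$. Let $S'\subseteq X'$ be a very general very ample surface; it has Du Val singularities. The class $\alpha|_{S'}$ is ample by Lemma \ref{lem:model}(i).

On a finite cover of $S'$, the sheaf $\mcal S_1$ induces a vector bundle. After rescaling $\alpha$, this bundle and its dual become ample when twisted by any class $y$ close to $\alpha$ or $\alpha/2$. Fujita vanishing then gives $H^1(S',\mcal S_j(jy+iS')|_{S'})=0$ for large divisible $j$ and all $i\ge0$. Hence $H^2(X',\mcal S_j(jy))=0$. Riemann-Roch, in which the part depending on $y$ is computed on very ample surfaces, now gives
\begin{equation}\label{eq:RR}
h^0(\mcal S_j(jy))\ge\chi(\mcal S_j(jy))=\chi(\mcal S_j)+q(y)j^5/24+O(j^4).
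\end{equation}
The same holds for the dual $\mcal S_j^*$. By Serre duality, $\chi(\mcal S_j)+\chi(\mcal S_j^*)$ is the length of $\mcal Ext^1(\mcal S_j,\OO_{X'})$, so it is nonnegative.

Let $y'$ be rational and close to $\alpha$, with $\gamma\cdot y'<0$. By \eqref{eq:CP} on $X$ and since $\gamma\cdot\Sigma=0$, neither $\mcal S_j(jy')$ nor $\mcal S_j^*(jy')$ has sections. Adding the two versions of \eqref{eq:RR} gives $q(y')\le0$. As $q(\alpha)=0$, the differential $6\gamma-\hat c_2$ of $q$ at $\alpha$ is a multiple of $\gamma$. This proves the first claim, after rescaling once more.

For the same $y'$ we get $\chi(\mcal S_j)\ge-\chi(\mcal S_j^*)\ge q(y')j^5/24+O(j^4)$. Substitute this into \eqref{eq:RR} and let $y'$ tend to $\alpha$.
\end{proof}

In particular, $\gamma$ is proportional to a rational class, so it takes a discrete set of values on integral divisors.

Let $B$ be $X$ or $X\times X$, and let $\pi\colon\PP(T_B)\to B$ be the bundle of tangent lines, with tautological class $\xi=\OO(1)$. Set
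$$P=\PP(T_X),\qquad Z=\PP(T_{X\times X}).$$
These have dimensions $5$ and $11$. The group $\C^*$ acts on $Z$ by scaling the first tangent vector, with rational quotient $Z\dashrightarrow P\times P$. Define a curve class $\delta$ on $X$, $X\times X$, $P$ and $Z$ by
$$\delta\cdot M=\gamma\cdot M,\qquad\delta\cdot(M_1\boxtimes M_2)=\gamma\cdot(M_1+M_2),\qquad\delta\cdot\xi=0.$$
It is movable by \eqref{eq:CP}.

\begin{lem}\label{lem:foliations}
The cotangent bundles of $X$, $P$ and $Z$ are $\delta$-semistable of slope zero. Let $\mcal F$ be a nonzero proper foliation on one of them with $\delta\cdot c_1(\mcal F)=0$. On $Z$, assume that $\mcal F$ is invariant under $\C^*$ and under the exchange of the factors.

Then $\mcal F$ is induced by $P\to X$, by $Z\to X\times X$, or by $Z\dashrightarrow P\times P$.
\end{lem}
\begin{proof}
Let a line bundle $M$ map nontrivially to a tensor bundle on $B$. Then $\delta\cdot M\le0$ by \eqref{eq:CP}. If equality holds, a multiple of $M$ is trivial on $U$, respectively $U\times U$, by Lemma \ref{lem:E}. By the Bochner principle \cite[Theorem A]{GGK19}, the image of $M$ at a general point is then invariant under the complexified holonomy group $\SL_3$, respectively $\SL_3\times\SL_3$. This settles the case of $X$.

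Applying this to Pl\"ucker coordinates, we see that a subsheaf of $\pi^*T_B$ has $\delta$-degree at most zero. If the degree is zero, its saturation is holonomy invariant on a general fibre of $\pi$. Similarly, an effective divisor of $\delta$-degree zero is empty over $U$, respectively $U\times U$, since the holonomy has no nonconstant invariant polynomials.

Semistability now follows from the Euler sequence. Both $\mcal F_v=\mcal F\cap\ker d\pi$ and $\mcal F_h=d\pi(\mcal F)$ have degree zero. So they are holonomy invariant, and $\mcal F_h$ is saturated in codimension one over $U$, respectively $U\times U$.

The stabiliser in $\SL_3$ of a nonzero vector preserves no nonzero proper subspace other than the line it spans. On $P$, therefore, $\mcal F_v$ is zero or $\ker d\pi$, and $\mcal F_h$ is zero, the tautological line, or $\pi^*T_X$. On $Z$ we also use the two symmetries. There $\mcal F_v$ is zero, tangent to the $\C^*$-orbits, or $\ker d\pi$, and $\mcal F_h$ is zero, the sum of the two tautological lines, or $\pi^*T_B$.

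If $\mcal F_h=0$ we are done, so suppose that $\mcal F_h\ne0$. If $\mcal F_v=\ker d\pi$, then integrability shows that $\mcal F_h$ is a pullback from $B$, and $\mcal F$ is not proper. In the remaining cases we obtain, over $U$, a lift $\OO(-1)\to T_P$ of the inclusion $\OO(-1)\subseteq\pi^*T_X$. For $Z$, this is done by descending $\mcal F$ to $P\times P$, projecting to the first tangent factor and restricting to $P\times\{p\}$, with $p$ general.

In coordinates in which the volume form is constant, such a lift is
$$\textstyle\sum v^i\partial/\partial x^i-\sum\Gamma^l_{ij}(x)v^iv^j\partial/\partial v^l$$
for a unique symmetric trace-free $\Gamma$. These symbols define a holomorphic connection on $T_U$. It extends to the orbifold locus of $X'$ by Hartogs' theorem. Chern-Weil theory on general very ample surfaces then gives $\hat c_2\equiv0$, contradicting Lemma \ref{lem:model}.
\end{proof}

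Fix an ample class $H'$ on $X'$. For small rational $t>0$, choose an ample rational class $y=\alpha+tH'+o(t)$. Below, the constants implicit in $\lesssim$ and $\asymp$ do not depend on $t$, and $m$ is large and divisible in terms of $t$. We have $y^3\asymp q(y)\asymp q(y/2)\asymp t$. Set
$$R_{j,m}=H^0(U,\Sym^j\Omega_U(my)).$$
The poles of these sections along $\Sigma$ have order $O(j+m)$: contract them with vector fields on an affine chart of $X'$. So if $D$ is the strict transform of $y$ plus a large multiple of $\Sigma$, then
$$R_{j,m}=H^0(X,\Sym^j\Omega_X(mD))\quad\text{for }j\le2m.$$
Set $L_P=\xi+D$ and $L_Z=\xi+D\boxtimes D$, so that
$$H^0(P,mL_P)=R_{m,m},\qquad H^0(Z,mL_Z)=\textstyle\bigoplus_jR_{j,m}\otimes R_{m-j,m}.$$
By Lemma \ref{lem:RR}, we have $\vol(L_P)\gtrsim t$, and $\theta\xi+D$ is big on $P$ for $0<\theta\le2$.

\begin{lem}\label{lem:balanced}
For small $t$ and all $i$, we have
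$$\eps_i(D)\asymp t^{1/3},\qquad\eps_i(L_P)\asymp t^{1/5},\qquad\eps_i(L_Z)\gtrsim t^{2/11}.$$
\end{lem}
\begin{proof}
Let $L$ be one of the three divisors, on a variety of dimension $n$. Lemma \ref{lem:RR} still applies after subtracting from $y$ a small multiple of $t$ times a fixed ample class. Hence, up to components of $\Sigma$, which do not affect the sections, $L$ is the sum of an effective divisor and $t$ times a fixed ample class. Thus $L$ is big and $\eps_n\gtrsim t$, whereas $\delta\cdot L\lesssim t$.

Since $\delta$ takes discrete values, Proposition \ref{pro:gap}(ii) yields a constant $R'\ge R$ with the following property: if $\eps_k>R'\eps_{k+1}$, then the associated foliation has $\delta$-degree zero. By Lemma \ref{lem:foliations} there is no such gap for $D$, and \eqref{eq:AI} gives the first claim.

We next treat $P$, and afterwards $Z$. Set $\nu=t$ for $P$ and $\nu=t^2$ for $Z$. Let $\varphi$ be one of the three fibrations in Lemma \ref{lem:foliations}, with general fibre $G$ of dimension $e$. Equip its base with $L_0=D$, $D\boxtimes D$ or $L_P\boxtimes L_P$ respectively. By the cases already treated, the last minimum of $L_0$ is larger than some $\sigma\asymp\nu^{1/(n-e)}$.

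We claim that a bounded multiple of $mL$ has $\gtrsim m^e$ sections which are linearly independent on $G$. For $P\to X$, this follows from Lemma \ref{lem:sections}, because $\dim R_{m,m}\gtrsim tm^5$ and $\eps_1(D)\asymp t^{1/3}$. For $Z\dashrightarrow P\times P$, it holds because $R_{j,m}\ne0$ for $m/3\le j\le2m/3$. For $Z\to X\times X$, multiply the sections from these two cases.

Let $\tau\le\sigma$. Choose sections of $mL_0$ whose leading terms at $\varphi(G)$ are the monomials of degree at most $\tau m$. Multiply their pullbacks by the sections in the claim, and by a fixed section to adjust the degree; this is possible as $3L-\varphi^*L_0$ is $\Q$-effective. We obtain $\gtrsim\tau^{n-e}m^n$ sections of $amL$, with $a$ bounded, no nonzero combination of which vanishes to order $>\tau m$ along $G$.

Taking $\tau=\sigma$ gives $\vol(L)\gtrsim\nu$. So $\eps_n\gtrsim\nu^{1/n}$ if there is no gap. Otherwise let $k$ be maximal with $\eps_k>R'\eps_{k+1}$, and let $\varphi$ induce the associated foliation. Then $\eps_{k+1}\asymp\eps_n$. Take $\tau=\min\{\sigma,\eps_{k+1}\}$. By Proposition \ref{pro:gap}(iii), no combination of our sections has multiplicity $>2a\eps_{k+1}m$ at a very general point of $G$. Thus $\tau^{n-e}\lesssim\eps_{k+1}^n$. As $\sigma\to0$ and $e>0$, this forces $\tau=\sigma$, and again $\eps_n\gtrsim\nu^{1/n}$.

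Finally, $\vol(L_P)\lesssim t$ by Lemma \ref{lem:sections}. The upper bound for $\eps_1(L_P)$ follows from \eqref{eq:AI}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:infinite}]
An infinite subgroup of $\GL(N^1(X))$ has an element of infinite order, so it suffices to contradict Assumption \ref{assumption}. Choose a rational $s\asymp t^{2/11}$ with $s<\eps_{11}(L_Z)$, and set $k=sm$ and $N=\binom{k+11}{11}$.

Embed $P$ diagonally in $Z$ by $[v]\mapsto[v,v]$. Its conormal bundle is an extension of $\pi^*\Omega_X(-\xi)$ by $\pi^*\Omega_X$. By Lemmas \ref{lem:sections} and \ref{lem:balanced}, vanishing to order $2k$ along $P$ imposes at most
$$\sum_{a+b<2k}h^0\big(X,\Sym^a\Omega_X\otimes\Sym^b\Omega_X\otimes\Sym^{m-b}\Omega_X(2mD)\big)\lesssim k^6m^5t$$
conditions on $H^0(Z,mL_Z)$. The ratio of this bound to $N$ is $\lesssim t/s^5\asymp t^{1/11}$. So Lemma \ref{lem:wronskian} applies to the action of $\C^*$ when $t$ is small.

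Since $K_Z=-6\xi$, the resulting semi-invariant section lies in a single summand $R_{a,Nm}\otimes R_{b,Nm}$ with $a+b\le Nm$. It therefore comes from a section on $P\times P$, which has order at least $Nk/2$ along the diagonal. Restricting to $P\times\{p\}$ gives a nonzero section of $a\xi+NmD$ of multiplicity at least $Nk/2$ at a very general point $p$.

The divisor $2NmL_P-(a\xi+NmD)$ is big. Hence $\eps_1(L_P)\ge s/4\asymp t^{2/11}$. This contradicts $\eps_1(L_P)\asymp t^{1/5}$ as $t\to0$.
\end{proof}

\section{Automorphisms in families}

\begin{pro}\label{pro:family}
Let $\mcal X\to T$ be a smooth projective family of Calabi-Yau threefolds over a variety. Then the groups $\Aut(X_t)$ fall into finitely many isomorphism classes.
\end{pro}
\begin{proof}
By Noetherian induction, we may shrink $T$ and pass to \'etale covers. So we assume that $T$ is smooth and connected, and that the local system $N^1(X_t)=H^2(X_t,\Z)/\text{torsion}$ is trivial.

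Let $\dagger$ denote the adjoint for the cup product on $H^3$. By \cite{CDK95}, the integral Hodge endomorphisms $\phi$ of the $H^3(X_t)$ with $\operatorname{tr}(\phi\phi^\dagger)\le4b_3$ form a scheme which is finite over $T$. Removing the images of its nondominant components, we may assume:
\begin{equation}\label{eq:hodge}
\text{every such $\phi$ remains a Hodge endomorphism on all nearby fibres.}
\end{equation}

\emph{Step 1. The nef cone is constant.} Suppose that the ample cone of $X=X_t$ is smaller than that of a very general fibre. Then some class $y$ in the relative interior of a facet of $\Nef(X)$ is ample on a very general fibre. Since $y^3>0$, this facet defines a primitive birational contraction of $X$.

We use the description of these contractions in \cite{Wil92,Wil97}. A small one persists under deformation. So there is an exceptional prime divisor $E$. As $y^2E=0$, it suffices to show that $E$ deforms along $T$. If $E$ is contracted to a point, this holds because $H^1(X,\OO_X(E))\simeq H^1(E,\OO_E)^*=0$.

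Otherwise $E$ is a conic bundle over a smooth curve $C$, of genus $g$ say, and $h^1(X,\OO_X(E))=g$. In the Kuranishi space $K$ of $X$, which is smooth, the locus $K_E$ where $E$ deforms is cut out by $g$ equations.

Let $\psi\colon H^1(C,\Z)\to H^3(X,\Z)$ be the pullback to $E$ followed by the Gysin map. It multiplies the cup product by $-2$, the degree of $E$ on a fibre. The endomorphism $\phi=\psi\psi^\dagger$ has the same rational image as $\psi$, and $\operatorname{tr}(\phi\phi^\dagger)=8g\le4b_3$. By \eqref{eq:hodge}, the germ $(T,t)$ maps to the locus $K'\subseteq K$ where the holomorphic $3$-form is orthogonal to the image of $\psi$.

The derivatives of this form span $H^{2,1}(X)$ modulo $H^{3,0}(X)$. So $K'$ lies in a smooth germ of codimension $g$. On the other hand $K_E\subseteq K'$. Indeed, the classes from $H^1(C)$ extend to a neighbourhood of $E$, so their images under $\psi$ are supported on any small deformation of $E$. Comparing dimensions gives $K_E=K'$, and $E$ deforms along $T$.

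\emph{Step 2. The automorphism groups form a local system.} An automorphism $h$ of $X_t$ acts on $K$, compatibly with the period map, and the period map is an embedding. Since $h^*$ preserves the cup product, \eqref{eq:hodge} applies to it. So $h$ fixes the image of $(T,t)$ pointwise, and it extends over a neighbourhood of $t$. The fibres have no vector fields, hence the scheme $\Aut(\mcal X/T)$ is \'etale over $T$.

The automorphisms with a given action on $N^1$ form an open and closed subscheme of finite type. By Step 1, they take a relatively ample class to a class which is ample on every fibre. The theorem of Matsusaka and Mumford \cite{MM64} then shows that this subscheme is proper over $T$. Therefore $\Aut(\mcal X/T)$ is a disjoint union of finite \'etale covers of $T$, and its fibres are isomorphic groups.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:bounded}]
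Assume that $\Aut(X)$ is infinite, and let $D$ be given by Proposition \ref{pro:infinite}. By Theorem \ref{thm:known}(i), either $D$ is big or it defines a fibration. Parts (ii) and (iii) of that theorem now give Theorem \ref{thm:bounded}.

They also show that the Calabi-Yau threefolds with infinite fundamental group are bounded. By Proposition \ref{pro:family}, these two bounded families contribute finitely many groups. For every other $X$ we have $|\Aut(X)|\le J$ by Proposition \ref{pro:finite}.
\end{proof}

\end{document}
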